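# Orthospectrum rigidity for hyperbolic surfaces with geodesic boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact hyperbolic surface with geodesic boundary, other than a pair of pants, is determined up to isometry by the unmarked lengths of its simple orthogeodesics. Among surfaces of a given complexity at least two, any positive proportion of these lengths suffices. The proof shows that, on every such surface, almost all repetitions among the lengths of simple closed geodesics are caused by isometries. We also answer a question of Masai and McShane: at most $(C|\chi|)^{18|\chi|}$ surfaces share a full orthospectrum, and this is optimal up to the constants.

## 1. Introduction

Let $X$ be a compact oriented hyperbolic surface with nonempty totally geodesic boundary. Write $\mathcal O(X)$ for its set of *orthogeodesics*, the unoriented geodesic arcs that meet $\partial X$ at right angles at both endpoints. Their lengths form a multiset $|\mathcal O(X)|$, the *orthospectrum*. The lengths of the embedded ones form the *simple orthospectrum* $|\mathcal O_s(X)|$. Basmajian [Bas] and Bridgeman [Bri] show
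$$\ell(\partial X)=\sum_{\ell\in|\mathcal O(X)|}4\log\coth\frac\ell2,\qquad \mathrm{Area}(X)=\sum_{\ell\in|\mathcal O(X)|}\frac4\pi\,\mathcal L\Big(\mathrm{sech}^2\frac\ell2\Big),$$
where $\mathcal L$ is the Rogers dilogarithm. The second identity was extended to all dimensions by Bridgeman–Kahn [BK], and to manifolds with cusped boundary by Vlamis–Yarmola [VY]. These identities raise the question of how much of the geometry the lengths of orthogeodesics determine.

Masai and McShane [MM] observe that different covers of one surface can have the same orthospectrum. They prove a finiteness theorem by a compactness argument and ask for a bound that depends only on the topology. Le Quellec [LQ] proves finiteness for both spectra, and shows that each of them determines a *generic* point of Teichmüller space.

In this paper we remove the genericity assumption for the simple orthospectrum and give the uniform bound for the full one. The *complexity* of a surface of genus $g$ with $b$ holes is $\xi=3g-3+b$. For $\xi\ge1$, the number of simple orthogeodesics of length at most $L$ has order $L^{2\xi}$, as does the number of simple closed geodesics.

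**Theorem 1.1.** *Let $X$ and $Y$ be compact oriented hyperbolic surfaces with nonempty totally geodesic boundary, with $X$ not a pair of pants.*

*(a) If $|\mathcal O_s(X)|=|\mathcal O_s(Y)|$, then $X$ and $Y$ are isometric.*

*(b) If $X$ and $Y$ have the same complexity $\xi\geq2$ and are not isometric, then $|\mathcal O_s(X)|$ and $|\mathcal O_s(Y)|$ have only $o(L^{2\xi})$ elements in common below $L$, counted with multiplicity.*

In (a) the surfaces are not assumed to be homeomorphic. A pair of pants has only six simple orthogeodesics, and our asymptotic method says nothing about it.

The proof passes through closed geodesics, where it gives the following.

**Theorem 1.2.** *Let $X$ and $Y$ be oriented finite-area hyperbolic surfaces of the same complexity $\xi\ge2$, with compact and possibly empty geodesic boundary. For all but $o(L^{2\xi})$ of the simple closed geodesics $\gamma\subset X$ of length at most $L$, every simple closed geodesic of $Y$ of length $\ell(\gamma)$ is the image of $\gamma$ under an isometry $X\to Y$.*

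Taking $Y=X$, almost every simple closed geodesic has multiplicity at most $|\mathrm{Isom}(X)|$. This is a density-one answer, on every such surface, to the question of whether simple multiplicities are bounded (see [MP]). The closest earlier results are generic. McShane–Parlier [MP] show that all multiplicities are one off a meagre set of surfaces. Baik–Choi–Kim [BCK] show that, off a meagre set, the entire simple length spectrum determines the surface.

For the full orthospectrum we prove:

**Theorem 1.3.** *There is an absolute constant $C$ such that at most $(C|\chi(X)|)^{18|\chi(X)|}$ isometry classes of compact oriented hyperbolic surfaces with geodesic boundary have orthospectrum $|\mathcal O(X)|$. Conversely, for every $k$ there are at least $(k/C)^k$ homeomorphic, pairwise non-isometric surfaces of Euler characteristic $-k$ with the same orthospectrum.*

The idea behind Theorems 1.1 and 1.2 is to treat simple geodesics as lattice points. In train track coordinates, the derivative of length takes only polynomially many values in $R$, up to an error $e^{-R}$, and most of these values satisfy no short integer relation. This forces a positive proportion of any large family of coincidences to come from a single rational linear map. We then renormalize by mapping classes and show that this map preserves disjointness of curves. It is therefore induced by a homeomorphism, which turns out to be an isometry. The argument tolerates small errors in the lengths, and this is what lets it apply to arcs.

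Several ingredients have earlier sources. Convexity of length in train track coordinates is due to Mirzakhani [Mir]; we quantify it by a rearrangement of the kind used in Aubry–Mather theory. Our flatness estimate rests on the counting idea of Birman–Series [BS], and on the torus it goes back to McShane–Rivin [MR]. Trace identities were used to recognize configurations of curves in [BCK]. The proof of Theorem 1.3 is independent of the rest. It combines Parlier's method of interrogating a spectrum [Par] with Bézout's theorem.

## 2. Background on hyperbolic surfaces

A *surface* is a connected oriented hyperbolic surface of finite area whose boundary is a union of closed geodesics. Its *holes* are its boundary components and cusps. Homeomorphisms are homeomorphisms of interiors, and isometries may reverse orientation. In this section and in §4 we assume $\xi\geq1$ and put $d=2\xi$. The letters $c,C$ denote positive constants that depend only on the data fixed at that point.

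### 2.1 Measured laminations

References for this subsection are [PH] and [ES]. A *curve* is a simple closed geodesic in the interior of $X$. A *multicurve* is a union of disjoint curves with positive integer weights.

Let $\mathcal{ML}$ be the space of measured laminations compactly supported in the interior. Train tracks give it a piecewise integral linear structure of dimension $d$, whose integer points are the multicurves. Lebesgue measure in these coordinates is the Thurston measure $\mathfrak m$, which is invariant under the mapping class group $\mathrm{Mod}$. Length $\ell$ and intersection number $i$ are continuous, and $i(\lambda,\mu)\le C\ell(\lambda)\ell(\mu)$.

Call $\lambda\in\mathcal{ML}$ *typical* if

- $i(\lambda,\mu)=0$ only when $\mu$ is a multiple of $\lambda$, and
- the numbers $i(\lambda,\alpha)$ are positive for all curves $\alpha$, and are distinct for distinct disjoint curves.

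Almost every lamination is typical, by Masur's unique ergodicity theorem [Mas] and Dehn–Thurston coordinates.

By Mirzakhani [Mir], the number of multicurves of length at most $L$ in a given $\mathrm{Mod}$-orbit is asymptotic to a positive multiple of $L^d$, and the frequencies of the orbits among all multicurves sum to one. In particular:

$(*)$ For each $\varepsilon>0$ there is $A$ such that, for large $L$, all but $\varepsilon L^d$ multicurves of length at most $L$ have weights at most $A$.

### 2.2 Mapping classes

Fix a finite union $\sigma$ of curves that fills $X$, so that $i(\sigma,\cdot)\asymp\ell$ on $\mathcal{ML}$. For $h\in \mathrm{Mod}$ put $|h|=i(\sigma,h\sigma)=|h^{-1}|$, and let $\mathcal H_L=\{h:|h|\le L\}$. Since $i(\sigma,h\lambda)=i(h^{-1}\sigma,\lambda)$, we have $\ell(h\lambda)\le C|h|\,\ell(\lambda)$.

Erlandsson–Souto [ES] prove that, on the space of geodesic currents,
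$$L^{-d}\sum_{h\in\mathrm{Mod}}\delta_{h\sigma/L}\longrightarrow c\,\mathfrak m\qquad(L\to\infty).\tag{2.1}$$

**Lemma 2.1.** *Every multicurve $v$ with all weights one has the form $hv_0$, where $v_0$ lies in a fixed finite set and $|h|\le C\ell(v)$.*

*Proof.* Choose a minimal subgraph $G$ of $v\cup\sigma$ that contains $v$ and whose complementary regions are discs or once-holed discs. It has length at most $C\ell(v)$ and no vertex of valence one. By minimality, a region with no hole meets other regions only along $v$. So the number of regions is bounded, and by Euler's formula so is the number of edges, ignoring vertices of valence two.

Hence $(G,v)=h(G_0,v_0)$ for one of finitely many models $(G_0,v_0)$. Each curve of $\sigma$ is homotopic to a path of boundedly many edges of $G_0$. Thus $\ell(h\sigma)\le C\ell(v)$. ∎

**Lemma 2.2.** *Let $\varepsilon>0$ and let $Z\subset\mathcal{ML}$ be a null set. There are a compact set $Q$ of typical laminations, disjoint from $Z$, and subsets $\mathcal H'_L\subset\mathcal H_L$, omitting at most $\varepsilon L^d$ elements for large $L$, with the following properties.*

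*(a) Every sequence $h_k\in\mathcal H'_{L_k}$ with $L_k\to\infty$ has a subsequence along which, for some $\lambda,\nu\in Q$ and every multicurve $\alpha$,*
$$\frac{h_k\alpha}{L_k}\longrightarrow\frac{i(\alpha,\nu)}{i(\sigma,\lambda)}\,\lambda .$$

*(b) For each multicurve $\alpha$, the fibers of $h\mapsto h\alpha$ on $\mathcal H'_L$ have size bounded independently of $L$.*

*Proof.* Take $Q$ of nearly full measure in $\{i(\sigma,\cdot)\le1\}$. Let $\mathcal H'_L$ consist of those $h$ for which both $h\sigma/L$ and $h^{-1}\sigma/L$ are within $\delta_L$ of $Q$. By (2.1), this omits at most $\varepsilon L^d$ elements if $\delta_L\to0$ slowly enough.

For (a), arrange that $h_k\sigma/L_k\to\lambda$ and $h_k^{-1}\sigma/L_k\to\nu$. Any limit $\eta$ of the bounded sequence $h_k\alpha/L_k$ has $i(\eta,\lambda)=0$ and $i(\eta,\sigma)=i(\alpha,\nu)$. Since $\lambda$ is typical, this determines $\eta$.

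If (b) fails, there are such $h_k$ and elements $g_k$ fixing $\alpha$ with $|g_k|\to\infty$ and $|h_kg_k|\le L_k$. For some curve $\beta$ of $\sigma$, a subsequence of $g_k\beta/|g_k|$ converges to some $\eta\ne0$. Then $i(\eta,\nu)=0=i(\eta,\alpha)$, which is impossible since $\nu$ is typical. ∎

### 2.3 Crossings

At a crossing $p$ of a leaf of $\lambda$ with a leaf of $\mu$, let $\theta_p\in(0,\pi)$ be the counterclockwise angle from the first to the second. Define $x_p$ by
$$\cos\theta_p=\tanh(x_p/2),\qquad \sin\theta_p=\mathrm{sech}(x_p/2).$$
In $\mathbb H^2$, this is the signed length of the projection of one leaf to the other.

**Lemma 2.3.** *Let $\gamma$ be a curve and $\lambda,\mu\in\mathcal{ML}$.*

*(a) If $\gamma$ crosses a curve $\beta$ at $p$, then $|x_p|\le\ell(\gamma)+\ell(\beta)$.*

*(b) The crossings with $|x_p|\ge R$ contribute at most $C\ell(\lambda)\ell(\mu)/R$ to $i(\lambda,\mu)$.*

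*(c) Any two crossings of $\gamma$ with $\mu$ satisfy $|x_p-x_{p'}|\le\ell(\gamma)$.*

*(d) Twist $X$ a signed distance $t$ along $\gamma$, and any distances along disjoint curves that miss $\gamma$. With a suitable sign convention, each $x_p$ on $\gamma$ changes by $t$, up to an error of at most $2\ell(\gamma)$.*

*Proof.* (a) The commutator of the two translations has trace $2-4\sinh^2\frac{\ell(\gamma)}2\sinh^2\frac{\ell(\beta)}2\sin^2\theta_p$. It is not elliptic, so this trace is at most $-2$.

(b) Two such leaves in $\mathbb H^2$ stay within distance one along a length $R$. The $\mu$-mass of the leaves passing within distance one of a point of $\lambda$ is at most $C\ell(\mu)$. Integrate this bound along $\lambda$.

For (c) and (d), parametrize the two arcs of $\partial\mathbb H^2$ cut off by a lift $\tilde\gamma$ by projecting them to $\tilde\gamma$. Then $x_p$ is the difference of the coordinates of the endpoints of the leaf. Part (c) holds because one leaf is disjoint from the translates of the other.

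In (d), the twist acts on each arc, after normalizing by a translation, as an increasing map that commutes with translation by $\ell(\gamma)$. This map fixes the ideal points of the untwisted region adjacent to $\tilde\gamma$, so it moves points by at most $\ell(\gamma)$. The two normalizations differ by $t$. ∎

Let $T_\gamma$ be the Dehn twist corresponding to $t=\ell(\gamma)$, and let $x_p(t)$ be the value of $x_p$ after twisting along $\gamma$ alone. The derivative of $\ell(\mu)$ along the twist is $\int_\gamma\cos\theta_p\,d\mu$ by [Ker]. Therefore
$$\ell(T_\gamma^m\mu)+i(\mu,\gamma)\ell(\gamma)-\ell(T_\gamma^{m+1}\mu)=\int_{m\ell(\gamma)}^{(m+1)\ell(\gamma)}\!\!\int_\gamma\frac{2\,d\mu(p)}{1+e^{x_p(t)}}\,dt.\tag{2.2}$$
The same formula holds for $T_\gamma^{-1}$ with the signs reversed.

## 3. Two covering constructions

Before turning to the proofs, we give two examples that mark the limits of the theorems. The first develops the observation of [MM].

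Let $P$ be a hyperbolic pair of pants. A cover of degree $k$ has Euler characteristic $-k$, and its orthospectrum consists of $k$ copies of $|\mathcal O(P)|$. The group $\pi_1(P)$ has at least $k!$ subgroups of index $k$: send one generator to a fixed $k$-cycle and the other to any permutation.

Two covers are isometric only if the subgroups are conjugate in $\mathrm{Isom}(\widetilde P)$. This group contains $\pi_1(P)$ with finite index, so each isometry class accounts for at most $Ck$ subgroups. There are at most $k+2$ topological types of cover. Hence one type contains at least $k!/(Ck^2)$ isometry classes, which proves the second half of Theorem 1.3.

Next, let $X$ be a one-holed torus. Its maximal abelian cover is a plane with a hole at each point of $\mathbb Z^2$, and the half-turns about the holes are isometries. The quotient by the group they generate is a four-holed sphere $Y$. The simple orthogeodesics of $X$ lift to the primitive lattice segments, and these project to simple orthogeodesics of $Y$. Thus $|\mathcal O_s(X)|\subset|\mathcal O_s(Y)|$, and Theorem 1.1(b) fails in complexity one.

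## 4. Rigidity for the simple orthospectrum

In this section we prove Theorems 1.1 and 1.2. Let $X$ and $Y$ have the same complexity. A *matching* is a set $\mathcal M$ of pairs $(\gamma,\gamma')$ of curves on $X$ and $Y$ such that

- both projections of $\mathcal M$ are injective,
- $\limsup_{L\to\infty} L^{-d}\,\#\{(\gamma,\gamma')\in\mathcal M:\ell(\gamma)\le L\}>0$, and
- for some fixed $s,s'\in\{1,2\}$ and $\kappa\in\mathbb R$, every pair satisfies
$$|s\,\ell_X(\gamma)-s'\ell_Y(\gamma')-\kappa|\le\exp\big(-\sqrt{\ell_X(\gamma)+\ell_Y(\gamma')}\big).$$

The parameters $s,s',\kappa$ and the error term are there to accommodate orthogeodesics.

**Theorem 4.1.** *Let $\mathcal M$ be a matching between $X$ and $Y$, neither of which is a four-holed sphere. Then some isometry $X\to Y$ takes $\gamma$ to $\gamma'$ for some $(\gamma,\gamma')\in\mathcal M$.*

Four-holed spheres remain allowed in the lemmas and propositions below, as we will need them in §4.5.

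### 4.1 Length in a chart

Let $\lambda_0$ be a typical lamination whose train track coordinates are linearly independent over $\mathbb Q$. Let $J$ be a short geodesic arc that crosses $\lambda_0$ and has its endpoints off $\lambda_0$. Then $J$ cuts $\lambda_0$ into finitely many *bands* of parallel segments, each spanning a geodesic quadrilateral with two sides on $J$.

The bands form a train track. Its weight space has dimension $d$, because changes of coordinates are piecewise rational linear. We identify it with $\mathbb R^d$ so that the integral weights form $\mathbb Z^d$.

A *word* is a finite sequence of oriented bands. For positive weights $v$, let $N_w(v)$ be the transverse measure of the leaves following the word $w$. Replace the bands by foliated rectangles of widths $v$. The points of $J$ that follow a word of length $n$ then form an intersection of $n$ intervals, whose endpoints are linear forms in $v$ with integer coefficients $O(n)$. Hence:

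$(**)$ $N_w$ is linear on each region cut out by the hyperplanes with integer coefficients $O(n)$.

In particular $N_w$ is linear near $\lambda_0$, so a word absent from $\lambda_0$ is absent from all nearby laminations. Train paths are uniform quasigeodesics, so the leaves of $\mu$ converge to leaves of $\lambda_0$ as $\mu\to\lambda_0$.

Carry out this construction for two disjoint arcs $J$. The two linear structures agree near $\lambda_0$. A *chart* is an open rational simplicial cone $U\ni\lambda_0$, so small that the following hold for both arcs.

- The arc cuts every $\mu\in U$ into segments that run through the slightly enlarged bands.
- Two such segments that cross, and run through a band in the same direction, make an acute angle.

Countably many charts cover almost all of $\mathcal{ML}$. On a chart, $\ell$ is comparable to the Euclidean norm $|\cdot|$.

Sums will always be taken in a chart. For multicurves $\alpha,\beta\in U$, the sum $\alpha+\beta$ is obtained by smoothing each crossing so as to turn through the acute angle. The signed count
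$$\omega(\alpha,\beta)=\sum_p\operatorname{sign}x_p$$
is Thurston's symplectic form, up to normalization. It is bilinear, alternating and nondegenerate [PH, §3.2], and $|\omega|\le i$.

We call two laminations *coherent* if they cross and all the $x_p$ have the same sign. If a rational point $\mu\in U$ is coherent with a curve $\gamma\in U$, then the smoothing always turns the same way. So, with the sign of the $x_p$,
$$T_\gamma^{\pm m}\mu=\mu+m\,i(\mu,\gamma)\,\gamma\qquad(m\ge0).\tag{4.1}$$
By continuity and Lemma 2.3(c), this also holds for any $\mu\in U$ that has a crossing with $\pm x_p>\ell(\gamma)$.

Define $\Delta(\lambda,\mu)=\ell(\lambda)+\ell(\mu)-\ell(\lambda+\mu)$.

**Lemma 4.2.** *For multicurves $\alpha,\beta\in U$,*
$$\Delta(\alpha,\beta)\ge\frac c{\ell(\alpha)+\ell(\beta)}\sum_pe^{-|x_p|},\tag{4.2}$$
*where the crossings are counted with weights. Consequently:*

*(a) $\ell$ is convex on $U$.*

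*(b) If $i(\alpha,\beta)=0$ then $\Delta(\alpha,\beta)=0$. Otherwise $\Delta(\alpha,\beta)\ge ce^{-2(\ell(\alpha)+\ell(\beta))}$.*

*(c) $\Delta(\lambda,\mu)\ge e^{-C/i(\lambda,\mu)}$ for all $\lambda,\mu\in U$ of norm at most one.*

*Proof.* Fix a band. Let $(y_j,z_j)$, $1\le j\le n$, be the positions of the endpoints of the segments of $\alpha$ and $\beta$ on its two ends, measured in the same direction. Replace these segments by the geodesic segments that match the $y_j$ with the $z_j$ in increasing order. Doing so in every band produces a representative of $\alpha+\beta$.

The distance $r(y,z)$ between points of the two ends satisfies
$$k(y,z):=-\partial_y\partial_z r=\frac{\sin\phi_1\sin\phi_2}{\sinh r}\ge c,$$
where $\phi_1,\phi_2$ are the angles at $J$. Put
$$n_+(y,z)=\#\{j:y_j<y,\ z_j>z\},\qquad n_-(y,z)=\#\{j:y_j>y,\ z_j<z\}.$$
The total length of the segments is $\iint k\,n_+$ plus a term independent of the matching. The difference $n_+-n_-$ is also independent of the matching, and the increasing matching has $\min(n_+,n_-)=0$. So the length saved is
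$$\iint k\min(n_+,n_-)\ge\frac cn\iint n_+n_-=\frac cn\sum|y_j-y_{j'}|\,|z_j-z_{j'}|,$$
where the sum runs over the crossing pairs.

A crossing at a definite distance from $J$ contributes at least $c\sin^2\theta_p\geq ce^{-|x_p|}$ to this sum. Every crossing is at a definite distance from one of our two arcs, so (4.2) follows.

Part (a) follows by homogeneity and continuity, and (b) follows from Lemma 2.3(a). For (c), we may assume that $\lambda$ and $\mu$ are rational and clear denominators. By Lemma 2.3(b), half of the crossings have $|x_p|\le C/i(\lambda,\mu)$, and we apply (4.2). ∎

Let $D_\lambda$ be the derivative of $\ell$ at $\lambda\in U$, which exists almost everywhere. By convexity and homogeneity, $D_\lambda\le\ell$ on $U$ and $D_\lambda(\lambda)=\ell(\lambda)$.

For $R\geq2$, a *chamber of level $R$* is a component of the complement in $U$ of the hyperplanes with integer coefficients at most $C_0R$ in absolute value. There are at most $R^C$ such hyperplanes and chambers.

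**Lemma 4.3.** *The derivative $D_\lambda$ is bounded. If $C_0$ is large enough then, off a null set, it varies by at most $e^{-R}$ on each chamber of level $R$.*

*Proof.* Two leaves that follow the same word of length $2n+1$ are $Ce^{-cn}$-close in the middle band. So there are numbers $F_w$ with
$$\ell(v)=\sum_{|w|=2n+1}F_wN_w(v)+O(e^{-cn}|v|).$$
Let $\lambda$ lie on no rational hyperplane. By $(**)$, the sum is a linear form $a_n$ on a region $B_n\ni\lambda$, and we may take $B_{n+1}\subset B_n\subset U$.

The cone $B_n$ is spanned by integer vectors of norm at most $n^C$. So it contains a ball of radius $n^{-C}$ about a unit vector. It follows that $\|a_{n+1}-a_n\|\le Cn^Ce^{-cn}$, and $a_n$ converges to some $a$ at a uniform exponential rate.

By convexity, every supporting form of $\ell$ at the center of that ball is within $Cn^Ce^{-cn}$ of $a_n$. Thus $a\le\ell$ on $U$. Also $a(\lambda)=\ell(\lambda)$, so $a=D_\lambda$ whenever the derivative exists. Since $a_n$ depends only on $B_n$, the lemma follows. ∎

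**Lemma 4.4.** *For every unit vector $w$, every $t\in\mathbb R$ and every $R\ge2$,*
$$\mathfrak m\{\lambda\in U:|\lambda|\le1,\ |D_\lambda(w)-t|\le e^{-R}\}\le CR^{-1/2}.$$

*Proof.* Suppose that $\lambda$ and $\mu=\lambda+uw$ both lie in this set. Bounding $\ell(\lambda+\mu)$ below by each of $D_\lambda$ and $D_\mu$ gives
$$2\Delta(\lambda,\mu)\le(D_\mu-D_\lambda)(\mu-\lambda)\le4e^{-R}.$$
By Lemma 4.2(c), $|u|\,|\omega(\lambda,w)|\le i(\lambda,\mu)\le C/R$.

Since $\omega$ is nondegenerate, the slab $|\omega(\cdot,w)|\le R^{-1/2}$ has measure at most $CR^{-1/2}$ in the unit ball. Outside the slab, each line parallel to $w$ meets our set in a subset of diameter at most $CR^{-1/2}$. ∎

**Lemma 4.5.** *Let $\mu\in U\cap\frac1N\mathbb Z^d$ be coherent with a curve $\gamma\in U$, and suppose both have length at most $L$, where $L\geq2$. Then the right derivative in $u$ satisfies*
$$\ell(\gamma)-\partial_u\ell(\mu+u\gamma)=\exp\Big(-\frac{u\,\ell(\gamma)}{i(\mu,\gamma)}+O(L)\Big)\qquad(u\ge0),$$
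*where the implied constant depends only on $U$ and $N$.*

*Proof.* Put $q=i(\mu,\gamma)$. By Lemma 2.3(a), every $x_p$ is $O(L)$. By (4.1), (2.2) and Lemma 2.3(d), the average of the left side over $[mq,(m+1)q]$ is $\exp(-m\ell(\gamma)+O(L))$. The left side is nonincreasing in $u$ and is at most $CL$. Comparing it with its averages over the neighboring intervals finishes the proof. ∎

### 4.2 Linearizing a matching

**Proposition 4.6.** *For any matching, $\kappa=0$. Moreover, there are charts $U$ for $X$ and $U'$ for $Y$, and $\varphi\in \mathrm{GL}_d(\mathbb Q)$, such that the pairs in $U\times U'$ with $\varphi(s\gamma)=s'\gamma'$ still form a matching.*

Finitely many charts contain all multicurves outside a set of arbitrarily small density. So we may assume that all pairs lie in one product $U\times U'$. We use primes for objects on $Y$.

Put $\hat\kappa=\kappa$ if $\kappa\ne0$, and $\hat\kappa=1$ otherwise. Given a constant $C_1$, call a linear form $b$ *$H$-resonant* if
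$$|b(w)+t\hat\kappa|\le\exp(-(\log H)^{C_1})$$
for some nonzero $(w,t)\in\mathbb Z^{d}\times\mathbb Z$ of norm at most $H$. We defer the proof of the next lemma to the end of the subsection.

**Lemma 4.7.** *For a suitable $C_1$ and all large $H$, the set of $\lambda\in U'$ with $|\lambda|\le1$ for which $D'_\lambda$ is $H$-resonant has measure at most $1/\log H$.*

*Proof of Proposition 4.6.* Write $v=s\gamma$ and $v'=s'\gamma'$. For some $\eta>0$ and arbitrarily large $L$, there are at least $2\eta L^d$ pairs with $|v|,|v'|\le L$ and
$$|\ell_X(v)-\ell_Y(v')-\kappa|\le\exp(-L^{1/3}).$$

Put $R(M)=(\log M)^{C_1+1}$ and $R=R(L)$. Choose $C_2$ so that, for large $M$, there are at most $(\log M)^{C_2}$ pairs of chambers of level $R(M)$ in $U\times U'$. Define
$$M_0=(\log L)^{C_2},\qquad M_{j+1}=(\log M_j)^{C_2},$$
stopping at the first term below a large constant $M_*$. The sum of $1/\log M_j$ over the terms $M_j\ge M_*$ is at most $2/\log M_*$.

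*Step 1: discarding resonances.* Discard the $o(L^d)$ pairs for which $v+[0,1]^d$ or $v'+[0,1]^d$ is not contained in a chamber of level $R$. For $u\in[0,1]^d$, attach to each remaining pair the forms $a=D_{v+u}$ and $b=D'_{v'+u}$.

By Lemma 4.7, the number of pairs with $H$-resonant $b$, averaged over $u$, is at most $CL^d/\log H$. So for a suitable $u$ we can discard at most $CL^d/\log M_*$ pairs and arrange that no $b$ is $H$-resonant for $H=L^{d+2}$, or for $H=M_j^5$ with $M_j\ge M_*$. We also choose $u$ to avoid the null sets of Lemma 4.3.

*Step 2: at most $M_0$ linear maps.* Sort the pairs into classes according to their chambers of level $R$. Let $\iota=1$ if $\kappa\ne0$, and $\iota=0$ otherwise. If $(a,b)$ is attached to one member of a class, then by Lemma 4.3 every member satisfies
$$|a(v)-b(v')-\iota\hat\kappa|\le CLe^{-R}.\tag{4.3}$$

Let $W$ be the span of the vectors $(v,v',\iota)$ in the class, and choose a basis of $W$ among them. Suppose the first components of this basis were dependent. Cramer's rule would give a nonzero integer vector $(0,w,t)\in W$ of norm at most $CL^{d+1}$ with $|b(w)+t\hat\kappa|\le CL^{d+1}e^{-R}$. Then $b$ would be $L^{d+2}$-resonant. Hence $(v',\iota)$ is a rational linear function of $v$ on each class.

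Discard the classes with fewer than $L^{d-1/2}$ members, which costs $o(L^d)$ pairs. In a remaining class, neither the $v$ nor the $v'$ lie in an affine hyperplane. Therefore $\iota=0$, that is $\kappa=0$, and $v'=\varphi v$ for some $\varphi\in\mathrm{GL}_d(\mathbb Q)$ depending on the class. Applying (4.3) to $d$ independent vectors shows that every pair in the class has
$$\|a-b\circ\varphi\|\le e^{-R/2}.\tag{4.4}$$

*Step 3: a map used by many pairs has small height.* Suppose $\varphi$ is used by at least $L^d/T$ pairs, where $T\le L^{1/2}$. Let $n$ be the index of $\Lambda=\mathbb Z^d\cap\varphi^{-1}\mathbb Z^d$ in $\mathbb Z^d$, so that $n\varphi$ is integral.

The convex body $\{|v|\le L,\ |\varphi v|\le L\}$ has volume at most $CL^d/\max(1,\|\varphi\|)$, and its points in $\Lambda$ lie in no hyperplane. By Blichfeldt's inequality, it contains at most $d+d!\,\mathrm{vol}/n$ such points. Thus
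$$n\max(1,\|\varphi\|)\le CT.\tag{4.5}$$

*Step 4: reducing the number of maps.* Suppose the remaining pairs use at most $M=M_j\ge M_*$ maps. Discard the maps used by fewer than $L^d/M^2$ pairs, which costs at most $L^d/M$ pairs. The other maps satisfy (4.5) with $T=M^2$.

Consider two pairs in the same chambers of level $R(M)$, with maps $\varphi_1,\varphi_2$ and indices $n_1,n_2$. Let $b$ be attached to the first. By (4.4) and Lemma 4.3,
$$\|b\circ(\varphi_1-\varphi_2)\|\le CM^2e^{-R(M)}.$$
The columns of $n_1n_2(\varphi_1-\varphi_2)$ are integer vectors of norm at most $CM^4$, and $b$ is at most $CM^6e^{-R(M)}$ in absolute value on each. Since $b$ is not $M^5$-resonant, $\varphi_1=\varphi_2$. So the remaining pairs use at most $M_{j+1}$ maps.

Iterate Step 4. If $M_*$ is large, at least $\eta L^d$ pairs survive, and they use fewer than $M_*$ maps. One map is used by at least $\eta L^d/M_*$ pairs. By (4.5), it lies in a finite set independent of $L$. Hence the same map occurs for arbitrarily large $L$. ∎

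*Proof of Lemma 4.7.* Put $n=d+1$ and $\hat D_\lambda(w,t)=D'_\lambda(w)+t\hat\kappa$. Let $R_0=(\log H)^2$ and $R_{j+1}=R_j^{\,p}$, where $p$ is a large constant, and set $C_1=2p^{2n}$.

Let $W_j(\lambda)\subset\mathbb R^n$ be the span of the integer vectors $z$ with $|z|\le H$ and $|\hat D_\lambda(z)|\le e^{-R_j}$. These spaces decrease with $j$. If $D'_\lambda$ is $H$-resonant then $W_{2n}(\lambda)\ne0$, and so
$$W_{j-1}(\lambda)=W_{j+1}(\lambda)\neq0\quad\text{for some odd } j<2n.$$

Fix $j$ and a chamber of level $R_j$ containing such a $\lambda$. Fix also a nonzero integer vector $z=(w,t)$ with $|z|\le H$ and $|\hat D(z)|\le e^{-R_j}$ at that point. Since $\hat\kappa\ne0$ and $H$ is large, $w\neq0$.

Let $\lambda$ now be any point of the chamber with $W_{j-1}(\lambda)=W_{j+1}(\lambda)$. Lemma 4.3 gives $|\hat D_\lambda(z)|\le(1+H)e^{-R_j}\le e^{-R_{j-1}}$, so $z\in W_{j+1}(\lambda)$. By Cramer's rule,
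$$|\hat D_\lambda(z)|\le CH^ne^{-R_{j+1}}\le e^{-R_{j+1}/2}.$$
By Lemma 4.4, such $\lambda$ form a set of measure at most $CR_{j+1}^{-1/2}$. Summing over the $R_j^C$ chambers and over $j$ gives at most $n/R_0\le 1/\log H$ when $p$ is large. ∎

### 4.3 Renormalization

We replace $\mathcal M$ by the matching of Proposition 4.6. Fix an integer $N\geq1$ such that $N\varphi$ and $N\varphi^{-1}$ are integral, and put
$$V=U\cap\varphi^{-1}U',\qquad E=\{\lambda\in V:\ell_X(\lambda)=\ell_Y(\varphi\lambda)\}.$$
We do not know that the cone $E$ has interior, and the next proposition serves as a substitute. Given $L_k\to\infty$, call a sequence *negligible* if it is $O(e^{-KL_k})$ for every $K$.

**Proposition 4.8.** *There are $L_k\to\infty$, elements $h_k\in\mathcal H_{L_k}$, a curve $\alpha_0$ and a typical lamination $\nu$ with the following properties. Each $h_k\alpha_0$ is the first member of a pair in $\mathcal M$. For every multicurve $\alpha$:*

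*(a) $h_k\alpha\in V$ for large $k$, and $\ell_X(h_k\alpha)/L_k\to i(\alpha,\nu)$;*

*(b) $\ell_X(h_k\alpha)-\ell_Y(\varphi h_k\alpha)$ is negligible.*

**Lemma 4.9.** *Let $P\subset E$ be compact, with $\lambda$ and $\varphi\lambda$ typical for all $\lambda\in P$. Let $K>0$ and $\delta_L\to0$. Then all but $o(L^d)$ of the multicurves $v$ with $\mathrm{dist}(v/L,P)\le\delta_L$ satisfy $|\ell_X(v)-\ell_Y(\varphi v)|\le e^{-KL}$.*

*Proof.* Call $v$ *bad* if $\ell_X(v)>\ell_Y(\varphi v)+e^{-KL}$. It suffices to count the bad $v$, because the same argument applied to $\varphi^{-1}$ and the multicurves $N\varphi v$ gives the other inequality. By $(*)$, we may assume that $v$ has weights at most $A$.

Choose a large constant $K'$, and then a larger constant $K''$. Let $Z_v$ be the set of laminations of length at most $K''L$ that cross every component of $v$ and have $|x_p|\ge K'L$ at all these crossings.

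*The set $Z_v$ has measure at least $c$.* Write the support of $v$ as $hv_0$, as in Lemma 2.1. On the set $h\{\ell\le1\}$ we have $\ell\le CL$ and $i(\cdot,v)\le C$. For each component $\gamma$ of $v$, Lemma 2.3(c) gives a sign such that $\pm x_p\ge-\ell(\gamma)$ at all crossings with $\gamma$. These signs are constant on a subset of measure at least $c$.

Apply to this subset the product of the twists $T_\gamma^{\pm n_\gamma}$, where $n_\gamma=\lceil K'L/\ell(\gamma)\rceil+3$. This adds at most $CK'L$ to lengths. By Lemma 2.3(d), almost all of the image lies in $Z_v$.

*Derivatives on $Z_v$ nearly support $\ell$ at $v$.* Let $\lambda\in Z_v$ and let $\gamma$ be a component of $v$. Their crossings have a common sign, and we let $\mu=T_\gamma^{\mp1}\lambda$ be the twist in the opposite direction. The crossings of $\mu$ with $v$ have $|x_p|\ge(K'-C)L$.

By Lemma 2.3(b), each $\eta\in\{\lambda,\mu,\gamma\}$ satisfies $i(\eta/\ell(\eta),v/L)\le C/L$. Since $P$ is compact and consists of typical laminations, these $\eta$ approach $P$ projectively, uniformly as $L\to\infty$. In particular they lie in $V$.

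By (4.1), $\lambda=\mu+q\gamma$ with $q=i(\mu,\gamma)$. Wherever $D_\lambda$ exists we have $qD_\lambda(\gamma)\ge\ell(\lambda)-\ell(\mu)$, so (2.2) gives
$$\ell(\gamma)-D_\lambda(\gamma)\le e^{-K'L/2}.\tag{4.6}$$

*The sets $Z_v$ have bounded overlap.* Two curves of length $O(L)$ that satisfy (4.6) for the same $\lambda$ have $\Delta\le2e^{-K'L/2}$. By Lemma 4.2(b), they do not cross. So almost every $\lambda$ lies in at most $(A+1)^\xi$ of the sets $Z_v$.

*Conclusion.* At almost every $\lambda\in E$ we have $D_\lambda=D'_{\varphi\lambda}\circ\varphi$. If such a point lies in $Z_v$, then (4.6) gives
$$\ell_X(v)\le D'_{\varphi\lambda}(\varphi v)+A\xi e^{-K'L/2}\le\ell_Y(\varphi v)+e^{-KL}.$$
So $Z_v\cap E$ is null when $v$ is bad. The union of the sets $L^{-1}Z_v$ over bad $v$ is therefore bounded, lies in a shrinking projective neighborhood of $P$, and meets the cone on $P$ in a null set. Its measure tends to zero. By the measure and overlap bounds, the number of bad $v$ is $o(L^d)$. ∎

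*Proof of Proposition 4.8.* By Lemma 2.1, there are a curve $\alpha_0$, a number $\varepsilon>0$ and arbitrarily large $L$ for which at least $2\varepsilon L^d$ elements $h\in\mathcal H_L$ send $\alpha_0$ to the first member of a pair. Apply Lemma 2.2 with
$$Z=\partial V\cup\{\lambda\in V:\varphi\lambda\text{ is not typical}\}.$$
At least $\varepsilon L^d$ of these elements lie in $\mathcal H'_L$. Call this set $\mathcal G_L$.

Consider a sequence from the sets $\mathcal G_L$, with $\lambda$ as in Lemma 2.2(a). The matched curves $h\alpha_0$ converge projectively to $\lambda$. So $\lambda$ lies in $\overline V$, hence in $V$, and hence in $E$. The set $Q\cap E$ is compact, because $Q$ misses $\partial V$.

Thus, for each multicurve $\alpha$, the points $h\alpha/L$ with $h\in\mathcal G_L$ approach a compact set $P=[t_1,t_2]\cdot(Q\cap E)$ with $t_1>0$. By Lemmas 4.9 and 2.2(b), for each $K$ all but $o(L^d)$ elements of $\mathcal G_L$ satisfy $|\ell_X(h\alpha)-\ell_Y(\varphi h\alpha)|\le e^{-KL}$.

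Enumerate the multicurves, and choose $L_k$ and $h_k\in\mathcal G_{L_k}$ so that this holds for the first $k$ of them with $K=k$. Finally, pass to the subsequence of Lemma 2.2(a) and rescale $\nu$. ∎

### 4.4 Constructing the isometry

Write $\alpha_k=h_k\alpha$. Statements about finitely many curves are understood to hold for large $k$. By a diagonal argument, we may assume that each of countably many quantities with finitely many possible values is eventually constant.

For multicurves $\alpha$ and $\beta$, the sum $\alpha_k+\beta_k$ is a smoothing of $\alpha_k\cup\beta_k$. It has bounded intersection with $h_k\sigma$, so it is the image under $h_k$ of one of finitely many multicurves. Hence
$$\Delta_X(\alpha_k,\beta_k)-\Delta_Y(\varphi\alpha_k,\varphi\beta_k)\quad\text{is negligible.}\tag{4.7}$$

**Lemma 4.10.** *For every curve $\alpha$ there are curves $\alpha'_k$ on $Y$ and a constant $\rho_\alpha\in\frac1N\mathbb Z$ with $\varphi\alpha_k=\rho_\alpha\alpha'_k$. Two curves $\alpha'_k,\beta'_k$ are equal, disjoint or crossing according as $\alpha,\beta$ are.*

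*Proof.* By (4.7) and Lemma 4.2(b), $\varphi\alpha_k$ and $\varphi\beta_k$ cross if and only if $\alpha$ and $\beta$ do.

Extend $\alpha$ to a pants decomposition. The images of its $\xi$ curves do not cross, so together they have at most $\xi$ components. Each pants curve is crossed by a curve that misses the others, so its image has a component shared with no other image. Thus each image is a multiple of a single curve. Distinct curves have distinct images, since some curve crosses exactly one of them.

Curves are primitive vectors of $\mathbb Z^d$, so $N\rho_\alpha$ and $N/\rho_\alpha$ are integers. Hence $\rho_\alpha$ takes finitely many values, and we may assume it is constant. ∎

Cutting $X$ along all curves of a pants decomposition except $\alpha$ leaves a *piece* $W\supset\alpha$, which is a one-holed torus or a four-holed sphere. Put $q(W)=1$ or $2$ respectively. The curves of $W$ correspond to the primitive vectors of $\mathbb Z^2/\pm$, and their intersection number is $q(W)|\det|$. Smoothing all crossings the same way adds the vectors, with suitable signs. Two curves are *Farey neighbors* if $|\det|=1$. By Lemma 4.10, the curves of $W$ are sent into a piece $W'_k\supset\alpha'_k$ of $Y$.

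**Lemma 4.11.** *We have $\rho_\alpha=q(W)/q(W'_k)$. Moreover, $\alpha$ has a Farey neighbor $\beta$ in $W$ such that $\rho_\beta=\rho_\alpha$, the curves $\alpha'_k,\beta'_k$ are Farey neighbors, and both $(\alpha_k,\beta_k)$ and $(\alpha'_k,\beta'_k)$ are coherent.*

*Proof.* First let $\beta$ be any curve with $\beta_k$ coherent with $\alpha_k$. Put $q=i(\alpha,\beta)$, $\rho=\rho_\alpha$ and $w_m=\varphi(\beta_k+mq\alpha_k)$. By (4.1), (4.7) and Lemma 4.5, for each fixed $m\geq0$,
$$\Delta_Y(w_m,q\rho\alpha'_k)=\exp\big(-m\,\ell_X(\alpha_k)+O(L_k)\big),\tag{4.8}$$
with an implied constant independent of $m$.

Recall that $\ell_X(\alpha_k)\asymp L_k$. By (4.2), there is a fixed $m_0$ such that the crossings of $w_{m_0}$ with $\alpha'_k$ have $|x_p|>\ell_Y(\alpha'_k)$. By Lemma 2.3(c), $w_{m_0}$ and $\alpha'_k$ are coherent.

Put $q'=i(w_{m_0},\alpha'_k)\in\frac1N\mathbb Z$. For $m\ge m_0$, Lemma 4.5 on $Y$ shows that the left side of (4.8) equals
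$$\exp\Big(-(m-m_0)\frac q{q'}\,\rho\,\ell_Y(\alpha'_k)+O(L_k)\Big).$$
Since $\rho\,\ell_Y(\alpha'_k)=\ell_X(\alpha_k)+o(1)$, taking $m$ large forces $q'=q$. By coherence,
$$|\omega'(\varphi\alpha_k,\varphi\beta_k)|=|\omega'(\rho\alpha'_k,w_{m_0})|=\rho_\alpha\, q.$$
The left side is symmetric in $\alpha$ and $\beta$, so $\rho_\beta=\rho_\alpha$.

Now take $\beta$ to be a Farey neighbor of $\alpha$ in $W$, so that $q=q(W)$. By Lemma 2.3(a) and (d), a fixed power of $T_\alpha$ makes $\beta_k$ coherent with $\alpha_k$. For each integer $r\ge0$, the curve $\beta_k+r\alpha_k$ is the image under $h_k$ of another Farey neighbor. It is also coherent with $\alpha_k$, since $|\omega|=i=q$. So all these curves have the same factor $\rho$.

Replace $\beta_k$ by $\beta_k+m_0q\alpha_k$. Then $\beta'_k$ is coherent with $\alpha'_k$, we have $i(\alpha'_k,\beta'_k)=q/\rho$, and each $\beta'_k+r\alpha'_k$ is a curve. If a prime $p$ divided the bounded integer $\det(\alpha'_k,\beta'_k)$, it would divide the vector $\beta'_k+r\alpha'_k$ for some $r<p$. So the determinant is $\pm1$, and $q/\rho=q(W'_k)$. ∎

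The *trace* of a curve or hole is $2\cosh(\ell/2)$. We recall the classical relations in a piece [Gol]. If $x,y,z$ and $x,y,z'$ are the traces of two adjacent Farey triangles, then
$$xy=z+z'+e.\tag{4.9}$$
On a torus $e=0$, and the boundary has trace $xyz-x^2-y^2-z^2+2$. On a sphere with boundary traces $t_1,\dots,t_4$, the number $e$ is one of
$$t_1t_2+t_3t_4,\qquad t_1t_3+t_2t_4,\qquad t_1t_4+t_2t_3,\tag{4.10}$$
according to how $z$ separates the boundary.

**Lemma 4.12.** *Suppose that $\xi\ge2$, or that $X$ and $Y$ are homeomorphic. Then $s=s'$, and there are homeomorphisms $f_k\colon X\to Y$ such that $(h_k\alpha_0,f_kh_k\alpha_0)\in\mathcal M$ and $\ell_X(\alpha_k)-\ell_Y(f_k\alpha_k)$ is negligible for every curve $\alpha$.*

*Proof.* Note that $\rho_{\alpha_0}=s'/s$, and that Lemma 4.10 sends $h_k\alpha_0$ to its partner in $\mathcal M$.

Let $\xi\ge2$. Every curve lies in a sphere piece, so $\rho_\alpha\ge1$ by Lemma 4.11. Hence torus pieces go to torus pieces, and the genus of $Y$ is at least that of $X$. The definition of a matching is symmetric, so the genera are equal, and $X$ and $Y$ are homeomorphic.

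Aramayona–Leininger [AL] prove that, except for the two-holed torus, the curve graph is an increasing union of finite subgraphs on each of which every injective simplicial map to the curve graph is induced by a homeomorphism. By Lemma 4.10, we obtain $f_k$ with $f_k\alpha_k=\alpha'_k$ for each $\alpha$ and all large $k$.

For the two-holed torus, the hyperelliptic quotient identifies the curve graph with that of the five-holed sphere (see [Luo]), and we apply [AL] there. Nonseparating curves are those lying in torus pieces, so our map preserves them. They correspond to the curves enclosing two branch points. The resulting homeomorphism therefore preserves the set of branch points, and it lifts.

In both cases the types of the pieces are preserved, so every $\rho_\alpha=1$. Proposition 4.8(b) gives the conclusion.

If $\xi=1$, apply Lemma 4.11 to $\alpha=\alpha_0$. Then $\rho_{\alpha}=\rho_\beta=1$, and there is a homeomorphism $f_k$ that agrees with $\varphi$ on all curves in the sector spanned by $\alpha_k$ and $\beta_k$. By (4.9), the trace of any curve is a fixed polynomial in the traces of finitely many curves in this sector. These traces are at most $e^{CL_k}$, so the conclusion extends to all curves. ∎

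**Lemma 4.13.** *In Lemma 4.12, suppose that $f_k$ preserves the lengths of the holes. Then $f_k$ is isotopic to an isometry for large $k$.*

*Proof.* Let $\mathcal T$ be the Teichmüller space with the boundary lengths of $X_k=h_k^*X$, and put $Y_k=(f_kh_k)^*Y\in\mathcal T$. Choose a finite filling set $F$ of curves whose traces give a proper smooth embedding $\mathcal T\subset\mathbb R^F$. By Wolpert's duality [Wol], the twist fields along the curves of $F$ span every tangent space.

Traces are semialgebraic functions of the exponentials of any system of Fenchel–Nielsen coordinates. So $\mathcal T$ is semialgebraic, and the twist by $t$ along a curve is semialgebraic in the point and in $e^t$.

For $T\ge2$, let $\varepsilon(T)$ be the supremum of the $\varepsilon\le1$ with the following property: any two points of $\mathcal T$ with coordinates at most $T$, and at distance at most $\varepsilon$, are related by successive twists along the curves of $F$, once each, with $|e^t-1|\le1/T$.

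By compactness and the implicit function theorem, $\varepsilon(T)>0$. By the Tarski–Seidenberg theorem, this function is semialgebraic. Hence $\varepsilon(T)\ge T^{-C}$ for large $T$ [BCR, §2.6].

Take $T=e^{CL_k}$. The distance from $X_k$ to $Y_k$ is negligible, so they are related by twists of size at most $2/T$. For a fixed curve $\gamma$, apply these twists to $h_k^{-1}\gamma$ to get
$$|\ell_X(\gamma)-\ell_Y(f_k\gamma)|\le\frac2T\sum_{\alpha\in F}i(\gamma,h_k\alpha)=O(L_k/T)\longrightarrow0.$$
So $f_k^*Y\to X$. The extended mapping class group acts properly discontinuously, so $f_k^*Y=X$ for large $k$. ∎

*Proof of Theorem 4.1.* By Lemmas 4.12 and 4.13, it remains to compare the holes of $X_k$ and $Y_k$. For the one-holed torus, the formula for the boundary trace shows that they agree.

Let $\xi\ge2$. Any hole lies in a sphere piece. Label the boundary of that piece so that $t_1$ is the trace of the hole and $t_4$ is the trace of a curve of $X$. For a hole, let $\delta_j$ be the difference between its traces in $X_k$ and $Y_k$, which we may assume is constant. The traces of curves tend to infinity and differ negligibly. By (4.9), the quantities (4.10) also differ negligibly.

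Suppose $t_2$ and $t_3$ both belong to holes, or both belong to curves. Then the third quantity shows that $\delta_1t_4$ is bounded, so $\delta_1=0$.

Otherwise, say $t_2$ belongs to a hole and $t_3$ to a curve. Then $\delta_1t_4+\delta_2t_3\to0$ and $\delta_1t_3+\delta_2t_4\to0$. So $\delta_2=-\delta_1$ and $\delta_1(t_4-t_3)\to0$. If the two curves are distinct, then $|t_4-t_3|\to\infty$ because $\nu$ is typical, and $\delta_1=0$.

If the two curves coincide, then $X$ is a two-holed torus, and both $t_1+t_2$ and $t_1t_2$ agree. The holes then agree after composing $f_k$, if necessary, with the hyperelliptic involution. This involution fixes every curve. ∎

### 4.5 From curves to orthogeodesics

*Proof of Theorem 1.2.* First let $Y=X$. For each length attained by at least two $\mathrm{Isom}(X)$-orbits of curves, choose one curve from each orbit and permute the chosen curves cyclically. If the theorem failed, the graph of this permutation would be a matching, contradicting Theorem 4.1.

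Now let $Y$ not be isometric to $X$. By the first case, all but $o(L^d)$ curves of $X$ have multiplicity at most $|\mathrm{Isom}(X)|$. If the theorem failed, choosing one pair of curves for each common length would give a matching, and hence an isometry. ∎

From now on the surfaces are compact with nonempty boundary. A simple orthogeodesic $a$, together with the boundary components it meets, spans a pair of pants. Let its cuffs have lengths $b_1,b_2,b_3$, and put $C_j=\cosh(b_j/2)$ and $S_j=\sinh(b_j/2)$.

We say that $a$ has *type* $s(a)=1$ if it joins cuffs 1 and 2, and type $s(a)=2$ if it joins cuff 1 to itself. In the two cases, respectively, hexagon trigonometry [Bus] gives
$$\cosh\ell(a)=\frac{C_3+C_1C_2}{S_1S_2},\qquad\sinh^2\frac{\ell(a)}2=\frac{C_2^2+C_3^2+2C_1C_2C_3}{S_1^2}.\tag{4.11}$$

Let $v(a)$ be the union of the cuffs in the interior of $X$, and let $\gamma(a)$ be its longest component. The map $v$ has bounded fibers, and $\ell(v(a))\asymp\ell(a)$. So each $\mathrm{Mod}$-orbit of simple orthogeodesics has $\asymp L^d$ elements of length at most $L$.

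**Lemma 4.14.** *Let $\varepsilon>0$. Outside a set of simple orthogeodesics with at most $\varepsilon L^d$ elements of length at most $L$ for large $L$, the map $\gamma$ has bounded fibers and*
$$2\ell(a)=s(a)\,\ell(\gamma(a))+\kappa(a)+O(e^{-c\ell(a)}).$$
*Here $\kappa(a)$ takes finitely many values, and equals $-2\log(S_1S_2)$ in type 1.*

*Proof.* By Lemma 2.1, an arc with length in $[L/2,L]$ has the form $ha_0$, with $a_0$ in a finite set and $h\in\mathcal H_{CL}$. For each dyadic $L$, keep the arcs for which $h\in\mathcal H'_{CL}$, where Lemma 2.2 is applied with a small multiple of $\varepsilon$. Lemma 2.2(b) bounds the fibers.

If $v(a)$ has two components, their lengths differ by at least $cL$ for large $L$. This follows from Lemma 2.2(a) and the compactness of $Q$. In every case, the estimate now follows from (4.11). ∎

*Proof of Theorem 1.1.* Suppose $X$ and $Y$ have the same complexity, and that a set of simple orthogeodesics of $X$ of positive upper density admits a length-preserving injection $a\mapsto a'$ into those of $Y$. Discard the exceptional arcs of Lemma 4.14 on both surfaces. Pass to a subset of positive upper density on which the boundary components met by $a$ and $a'$ are fixed, and on which $\gamma(a)$ and $\gamma(a')$ are injective. After removing finitely many arcs, the pairs $(\gamma(a),\gamma(a'))$ form a matching, with $s=s(a)$, $s'=s(a')$ and $\kappa=\kappa(a')-\kappa(a)$.

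Theorem 4.1 now proves (b). In (a), the growth of the spectrum shows that the complexities agree. So Theorem 4.1 proves (a) unless one surface, say $X$, is a four-holed sphere.

If $Y$ is a one-holed torus, build the matching from the arcs of type 2 on $X$. Lemma 4.11 gives $s'/s=\rho_{\alpha_0}=2$, which is impossible since $s=2$.

If $Y$ is a four-holed sphere, use the arcs of type 1. By Lemma 4.12, their partners have type 1. Since $\kappa=0$, we have $S_1S_2=S_1'S_2'$. Along the pairs $(h_k\alpha_0,f_kh_k\alpha_0)$, the difference $C_3-C_3'$ is negligible, so (4.11) gives $C_1C_2=C_1'C_2'$. Hence $\{b_1,b_2\}=\{b_1',b_2'\}$.

The Klein four-group in $\mathrm{Mod}$ fixes every curve and permutes the holes simply transitively. Composing $f_k$ with one of its elements, we may assume that it preserves the traces $t_1,t_2$ of the two holes joined by the arc. The quantities (4.10) agree on $X$ and $Y$. Therefore so do
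$$t_3t_4,\qquad t_3+t_4,\qquad (t_1-t_2)(t_3-t_4).$$
So either $t_3$ and $t_4$ are preserved, or they are exchanged and $t_1=t_2$. In the second case we compose with the element that exchanges both pairs of holes. Lemma 4.13 completes the proof. ∎

## 5. Counting surfaces with a given orthospectrum

In this section we prove the upper bound in Theorem 1.3. All constants are absolute. Let $Y$ have the same orthospectrum as $X$. By Bridgeman's identity, $\chi(Y)=\chi(X)$. Put $n=3|\chi(X)|$.

### 5.1 Decomposition into hexagons

Call the boundary components of $\widetilde Y$ *lines*. The *cell* of a line is the set of points at least as close to it as to any other line. The orthogeodesics dual to the edges of this Voronoi decomposition cut $Y$ into right-angled polygons [BE]. We cut these further into hexagons, using $n$ orthogeodesics in all.

The *pattern* of $Y$ consists of the gluing of the hexagons and their grouping into polygons. There are at most $(4n)^n$ patterns, and we fix one.

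For an orthogeodesic $a$, put $t_a=\cosh\ell(a)$. This is a function on the Teichmüller space with free boundary lengths, and its values on the $n$ cutting arcs are global coordinates.

Represent lines by their outward unit normals in $\mathbb R^{2,1}$, so that two lines joined by $a$ have inner product $-t_a$. The three normals of a hexagon have Gram determinant $-\delta^2$ with $\delta>0$. To the $n$ coordinates, adjoin $\delta^{\pm1}$ for each hexagon and $(t_a^2-1)^{-1}$ for each cutting arc.

The change of basis between the normals of adjacent hexagons is polynomial of bounded degree in these $O(n)$ variables. So if $a$ passes through $m$ hexagons, then $t_a$ is a polynomial of degree $O(m)$.

Let $V_0$ be the complex Zariski closure of Teichmüller space in these variables. It is irreducible of dimension $n$. It is a component of a variety defined by $O(n)$ equations of bounded degree, so its degree is at most $C^n$.

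### 5.2 Short generators

Two lines are *neighbors* if their cells meet, that is, if they bound a common polygon. Call an orthogeodesic *basic* if it has a lift joining lines $G,G'$ such that either

- $G$ and $G'$ are neighbors, or
- they have a common neighbor $G_1$, and the feet on $G_1$ of the perpendiculars from $G$ and $G'$ are at most four periods of $G_1$ apart.

The feet on $G_1$ are ordered in the same way as the lines, so being basic depends only on the pattern. There are $O(n^4)$ basic orthogeodesics, and each passes through $O(n)$ hexagons.

**Lemma 5.1.** *Let $V\subset V_0$ be an irreducible subvariety of positive dimension containing $Y$. Let $a$ be an orthogeodesic that is shortest in $Y$ among those for which $t_a$ is nonconstant on $V$. Then $a$ is basic.*

*Proof.* Such an $a$ exists because the $n$ cutting arcs determine the other variables up to finitely many choices. Let a lift $\tilde a$ run from $G$ to $G'$, and suppose these are not neighbors.

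First suppose that $\tilde a$ meets the cells of two other lines $G_1,G_2$, at points $p_1,p_2$ in this order. Then
$$\mathrm{dist}(G_1,G_2)\le \mathrm{dist}(G_1,p_1)+\mathrm{dist}(p_1,p_2)+\mathrm{dist}(p_2,G_2)\le\ell(a).$$
Equality would force $G_1=G$ if $p_1\ne p_2$, and would make $G,G'$ neighbors if $p_1=p_2$. So the inequality is strict. In the same way, the distances from $G_1,G_2$ to $G,G'$ are less than $\ell(a)$.

The five corresponding functions are therefore constant on $V$. The Gram determinant of the four normals vanishes identically. This is a quadratic equation for $t_a$ with leading coefficient $\sinh^2\mathrm{dist}(G_1,G_2)\neq0$. So $t_a$ is constant on $V$, a contradiction.

Hence $\tilde a$ meets exactly one other cell, and its line $G_1$ is a common neighbor of $G$ and $G'$. Let $b$ be the period of $G_1$ and let $y$ be the distance between the two feet. Suppose $y>4b$.

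Translate $G'$ by $j$ periods toward $G$, for $0\le j\le4$, and let $u_j$ be the hyperbolic cosine of its distance from $G$. If $r$ and $r'$ are the distances from $G_1$ to $G$ and $G'$, then
$$u_j=\sinh r\sinh r'\cosh(y-jb)-\cosh r\cosh r'.$$
Thus $u_0>u_1>\dots>u_4$ at $Y$, so $u_1,\dots,u_4$ are constant on $V$. The same formula gives the identity
$$(u_0-u_3)(u_2-u_3)=(u_1-u_4)(u_1-u_2)$$
on $V_0$. So $t_a=u_0$ is constant on $V$, again a contradiction. ∎

*Proof of Theorem 1.3.* We construct irreducible varieties $V_0\supset V_1\supset\dots\supset V_n=\{Y\}$. Given $V_j$, take $a$ as in Lemma 5.1, and let $V_{j+1}$ be a component through $Y$ of $V_j\cap\{t_a=t_a(Y)\}$. The dimension drops by one at each step.

The value $t_a(Y)$ is determined by $V_j$ and the orthospectrum. Indeed, remove from $|\mathcal O(X)|$, with multiplicity, the lengths of all orthogeodesics whose functions are constant on $V_j$. Then $\ell_Y(a)$ is the least remaining element.

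So, given $V_j$, there are $O(n^4)$ possible hypersurfaces, each of degree $O(n)$. By Bézout's theorem, the degrees of all possible $V_{j+1}$ sum to at most $Cn^5\deg V_j$. Each pattern therefore accounts for at most $(Cn^5)^n$ surfaces.

Summing over the patterns gives at most $(Cn)^{6n}$ surfaces, which is the stated bound. The lower bound was proved in §3. ∎
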